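\documentclass[12pt]{amsart}
\usepackage[a4paper, total={156mm, 224mm}, centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\A{\mathbb{A}}\def\P{\mathbb{P}}\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\D{\mathbb{D}}
\def\sM{\mathcal{M}}\def\sL{\mathcal{L}}\def\sS{\mathcal{S}}
\def\sB{\mathcal{B}}\def\sK{\mathcal{K}}\def\sX{\mathcal{X}}
\def\sP{\mathcal{P}}\def\sO{\mathcal{O}}\def\sE{\mathcal{E}}
\def\olQ{\overline{\Q}}\def\Kab{K^{\mathrm{ab}}}
\def\hc{h_{\mathrm{crit}}}\def\hS{\hat h_S}\def\hP{h_{\P}}
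\def\ee{\mathrm{e}}\def\mm{\mathrm{m}}
\def\FL{\operatorname{FL}}\def\Gal{\operatorname{Gal}}
\def\Res{\operatorname{Res}}

\title[Small critical height over abelian extensions]{Polynomial bounds for rational maps of small critical height in terms of the degree over abelian extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d\geq2$ and $n\geq1$. We prove that there is an exponent $\kappa=\kappa(d,n)$ with the following property. For every $D\geq2$, at most $D^\kappa$ conjugacy classes of rational maps of degree $d$, other than flexible Latt\`es maps, have critical height at most $D^{-\kappa}$ and degree at most $D$ over the maximal abelian extension of some number field of degree at most $n$. Both bounds are optimal apart from the value of $\kappa$. In particular, for such a postcritically finite class, the degree over $\Kab$ grows at least like a fixed power of the degree over $\Q$. This extends a theorem of G.-R.~Zhang on polynomials defined over $\Kab$. The result also holds over certain non-abelian extensions, and for one-parameter families with a marked point.
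\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main theorem}
Let $\sM_d$ be the moduli space of rational maps of degree $d\geq2$ on $\P^1$. The \emph{critical height} of a map $f\in\olQ(z)$ of degree $d$ is
\[
\hc(f)=\sum_c\hat h_f(c),
\]
where $\hat h_f$ is the canonical height and $c$ runs over the $2d-2$ critical points, with multiplicity. It descends to $\sM_d(\olQ)$ and vanishes exactly at the postcritically finite (PCF) classes. These include the flexible Latt\`es locus $[\FL_d]$, which has dimension one when $d$ is a square and must be left out of any finiteness statement.

Ingram \cite{Ing18} showed that $\hc$ is comparable to an ample height away from the Latt\`es maps. So there are only finitely many small points of bounded degree over $\Q$ outside $[\FL_d]$. Over the maximal abelian extension $\Kab$ of a number field $K$, Northcott's theorem is not available. G.-R.~Zhang \cite[Theorem~1.1]{Zha26} proved nonetheless that, for some $\epsilon_{K,d}>0$, only finitely many \emph{polynomial} classes defined over $\Kab$ have critical height below $\epsilon_{K,d}$. Ingram and Mello \cite{IM26} independently treated PCF polynomials over the cyclotomic closure, and Sano \cite{San26} listed the PCF maps $z^d+c$ over $\Q^{\mathrm{ab}}$. For abelian points in the dynamical plane of one map, see Ferraguti--Pagano \cite{FP26} and Ji--Song--Xie \cite{JSX26}.

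For the Weil height one knows more. Amoroso and Zannier gave a lower bound which is polynomial in the degree over $\Kab$ \cite{AZ00}, and a gap on $\Kab$ which depends only on $[K:\Q]$ \cite{AZ10}. We prove a result with both features for the critical height. For a field $\sL\subseteq\olQ$, put
\[
\sS_d(\sL;D,\kappa)=\left\{\alpha\in\sM_d(\olQ)\setminus[\FL_d]\colon[\sL(\alpha):\sL]\leq D,\ \hc(\alpha)\leq D^{-\kappa}\right\}.
\]
Call $\sL$ \emph{$n$-admissible} if it is Galois over a number field $K$ with $[K:\Q]\leq n$, and the quotient of $\Gal(\sL/K)$ by its center has exponent at most $n$. Such fields were studied by Amoroso--David--Zannier \cite{ADZ14}. The main examples are the fields $\Kab$ with $[K:\Q]\leq n$.

\begin{theorem}\label{thm:main}
Let $d\geq2$ be an integer.

\textup{(1)} For every $n\geq1$ there is $\kappa=\kappa(d,n)>0$ such that, for all $D\geq2$,
\[
\#\bigcup_{\sL\ n\textup{-admissible}}\sS_d(\sL;D,\kappa)\leq D^\kappa.
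\]

\textup{(2)} There is $\kappa=\kappa(d)>0$ such that $\#\sS_d(\Kab;D,\kappa)\leq D^\kappa$ for every number field $K$ and all $D\geq D_0(K)$, where $D_0(K)$ depends only on $K$.
\end{theorem}

The union in (1) is finite and stable under $\Gal(\olQ/\Q)$. This gives the following statements at once.

\begin{corollary}\label{cor:main}
Let $[K:\Q]\leq n$ and $\alpha\in\sM_d(\olQ)\setminus[\FL_d]$.

\textup{(1)} With $\kappa=\kappa(d,n)$ and the convention $1/0=\infty$,
\[
[\Kab(\alpha):\Kab]\geq\frac12\min\left\{[\Q(\alpha):\Q],\frac1{\hc(\alpha)}\right\}^{1/\kappa}.
\]

\textup{(2)} For every $D\geq1$ there are $\epsilon>0$ and a finite set of PCF classes, both depending only on $d,n,D$, such that $\alpha$ lies in this set whenever $[\Kab(\alpha):\Kab]\leq D$ and $\hc(\alpha)<\epsilon$.
\end{corollary}

The case $D=1$ of (2) contains \cite[Theorem~1.1]{Zha26} and the conjectures of \cite[\S~1.6]{Zha26}. Our concern is the dependence on $D$ and $K$. The next example shows that a power of $D$ is the right shape for both bounds in Theorem~\ref{thm:main}.

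\begin{example}\label{ex}
Let $f_c(z)=z^d+c$ and $D=d^{k-1}$. The polynomial $f_c^{\circ k}(0)\in\Z[c]$ is monic of degree $D$. If $f_c^{\circ k}(0)=\zeta$ is a root of unity, then $c$ is an algebraic integer of degree at most $D$ over $\Q^{\mathrm{ab}}$, and all its conjugates satisfy $|c|\leq2$. From $\max\{|f_c(z)|,2\}\leq2\max\{|z|,2\}^d$ we get
\[
\hc(f_c)=(d-1)d^{-k}\hat h_{f_c}(\zeta)\leq(\log2)/D.
\]
Varying $\zeta$ gives infinitely many such classes. Also, $f_c^{\circ k}(0)$ has simple roots, since its derivative is $1$ modulo $d$. So there are at least $D/(d-1)$ polynomial PCF classes of degree at most $D$ over $\Q$.
\end{example}

\subsection{Families with one marked point}
The same argument extends \cite[Theorem~1.3]{Zha26}.

\begin{theorem}\label{thm:pair}
Let $B$ be a geometrically integral curve over a number field $K_0$. Let $(f_t)_{t\in B}$ be a non-isotrivial family of rational maps of degree $d\geq2$, not all Latt\`es, and let $c:B\to\P^1$ be a non-preperiodic marked point, both defined over $K_0$. For every $n\geq1$ there is $\kappa>0$ such that, for all $D\geq2$, at most $D^\kappa$ points $t\in B(\olQ)$ satisfy $\hat h_{f_t}(c(t))\leq D^{-\kappa}$ and $[\sL K_0(t):\sL]\leq D$ for some $n$-admissible field $\sL$.
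\end{theorem}

\subsection{Notation and conventions}
(1) For a place $w$ of $\Q$, let $\mm_w$ be the Galois-invariant probability measure on the set of absolute values $v$ of $\olQ$ extending $|\cdot|_w$. For a tuple $x$, put $\|x\|_v=\max_i|x_i|_v$ and $\lambda_v(x)=\log\max\{1,\|x\|_v\}$. The affine and projective heights are
\[
h(x)=\sum_w\int\lambda_v(x)\,d\mm_w,\qquad\hP(x)=\sum_w\int\log\|x\|_v\,d\mm_w\quad(x\neq0).
\]
Powers of tuples are taken coordinatewise.

(2) The height of an integer polynomial is the logarithm of its largest coefficient in absolute value. We write $\Z[X]_{\leq L}$ for the polynomials of total degree at most $L$. The letter $C$ denotes constants that may change from line to line.

(3) A map is \emph{exceptional} if it is Latt\`es or conjugate to a power map or a signed Chebyshev polynomial. The exceptional classes form a closed subset of $\sM_d$ defined over $\Q$, consisting of $[\FL_d]$ and finitely many points; see \cite{Mil06} and \cite[\S~1.6]{Zha26}.

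\subsection{Strategy of the proof}
The outline comes from \cite{Zha26}, which builds on \cite{JSX26}; related ideas appear in \cite{FP26}. Frobenius or inertia produces conjugates of a small point that satisfy $p$-adic congruences, as in \cite{AD00,AZ00}. Applied far along a critical orbit, the congruences give curves linking the conjugate maps. Only boundedly many maps can be linked in this way.

Over an extension of $\Kab$ of degree $D$, the congruences are weaker and hold only at a fraction of the places above $p$. We also need a rate at each step. We therefore replace the three main tools of \cite{Zha26}.

First, we use auxiliary polynomials instead of equidistribution. At a point of small critical height, the polynomials of degree $L$ in the parameters have generators of height $O(\log^2L)$ (Proposition~\ref{prop:bases}). Generators built from iterates were used for a fixed map by Baker \cite{Bak06} and Looper \cite{Loo24}. Ours give a prime of almost good reduction (Proposition~\ref{prop:prime}) and turn congruences into algebraic relations (Proposition~\ref{prop:tube}).

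Second, instead of Zariski closures we use only relations of degree $D^{O(1)}$. We keep track of them with an ultrafilter, in the spirit of \cite{Hru13}. The resulting curves have very small height, but we do not show that they are preperiodic.

Third, the bound of Favre--Gauthier \cite[Theorem~3.46]{FG22} for intertwined polynomials is replaced by a statement that allows rational maps and small errors (Proposition~\ref{prop:rigid}). It rests on theorems of Levin and McMullen.

\subsection{The optimal exponent}
Example~\ref{ex} and the analogy with \cite{AZ00} suggest the following relative Lehmer statement.

\begin{conjecture}
For every number field $K$ and every $d\geq2$ there is $c>0$ such that $\hc(\alpha)\geq c/[\Kab(\alpha):\Kab]$ for all non-PCF $\alpha\in\sM_d(\olQ)$.
\end{conjecture}

We do not prove this. Our exponent $\kappa$ is not effective, and we give no quantitative lower bound for the at most $D^\kappa$ classes counted in Theorem~\ref{thm:main}. Corollary~\ref{cor:main}(1) does show that a polynomial lower bound in terms of $[\Q(\alpha):\Q]$ would imply one in terms of $[\Kab(\alpha):\Kab]$.

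\subsection*{Organization}
Section~\ref{sec:fam} reduces Theorem~\ref{thm:main} to a statement on marked families and constructs the generators of small height. Section~\ref{sec:rigid} contains the complex dynamics. The main argument is in \S~\ref{sec:proof}, and Theorem~\ref{thm:pair} is deduced in \S~\ref{sec:app}.

\section{Marked families}\label{sec:fam}
\subsection{Covering the moduli space}
\begin{definition}\label{def:fam}
A \emph{marked family} consists of a reduced closed subscheme $S\subseteq\A^N_\Q$, a pair $F$ of binary forms of degree $d$ over $\Q[S]$ with invertible resultant, and functions $c_1,\ldots,c_s\in\Q[S]$. Writing $f_a$ for the map defined by $F$ at $a$, we require:
\begin{enumerate}
\item[(a)] the map $a\mapsto[f_a]$ has finite fibers on $S(\C)$, and no $f_a$ is exceptional;
\item[(b)] $h(a)\leq C(\hS(a)+1)$ on $S(\olQ)$, where $\hS(a)=\sum_i\hat h_{f_a}(c_i(a))$.
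\end{enumerate}
\end{definition}

These conditions do not depend on the embedding, and they pass to closed subvarieties and principal open subsets. We always include the coefficients of $F$, the function $1/\Res F$, and the $c_i$ among the coordinates. Put
\[
z_{i,m}=F^{\circ m}(c_i,1),\qquad y_{i,m}(a)=f_a^{\circ m}(c_i(a))\in\P^1.
\]
The entries of $z_{i,m}$ are integer polynomials of degree at most $2d^m$ in the coordinates. By \cite[Theorem~3.1]{CS93},
\begin{equation}\label{eq:CS}
|h(z)-\hat h_{f_a}(z)|\leq C(h(a)+1)\qquad(a\in S(\olQ),\ z\in\P^1(\olQ)).
\end{equation}
Together with (b), this gives a constant $C$, independent of $m$, such that
\begin{equation}\label{eq:growth}
\sum_ih(y_{i,m}(a))\geq(d^m/C-C)h(a)-Cd^m.
\end{equation}

\begin{theorem}\label{thm:fam}
Let $S$ be a marked family. Both assertions of Theorem~\ref{thm:main} hold for the sets
\[
\left\{a\in S(\olQ)\colon[\sL(a):\sL]\leq D,\ \hS(a)\leq D^{-\kappa}\right\},
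\]
with $\kappa$ depending on the family in place of $d$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:fam}]
Consider the $\Q$-variety of tuples $(F,c_1,\ldots,c_{2d-2})$, where $\Res F\ne0$ and the $c_i\in\A^1$ are the critical points with multiplicity. It surjects onto $\sM_d$. Let $V\subseteq\sM_d$ be an irreducible locally closed subvariety without exceptional points. A closed point of the fiber over the generic point of $V$ spreads out to an affine variety $S$, finite and surjective over a dense affine open subset of $V$. By finiteness and Ingram's inequality for non-Latt\`es maps \cite[Theorem~1]{Ing18},
\[
h(a)\leq C(h_{\sM_d}([f_a])+1)\leq C(\hc(f_a)+1),
\]
where $h_{\sM_d}\geq0$ is an ample height. So $S$ is a marked family with $\hS(a)=\hc(f_a)$, and $[\Q(a):\Q([f_a])]$ is bounded.

By Noetherian induction, finitely many such families cover the non-exceptional locus. Apply Theorem~\ref{thm:fam} to each, with $D$ replaced by a fixed power of $D$. Then enlarge $\kappa$ to account for the number of families and for the exceptional classes outside $[\FL_d]$.
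\end{proof}

\subsection{Generators of small height}
\begin{proposition}\label{prop:bases}
Let $S$ be an irreducible marked family of positive dimension. After replacing $S$ by a dense principal open subset, suitably embedded, there is $C$ with the following property. For every integer $L\geq2$ there are finite sets
\[
\sB_L\subseteq\Z[X]_{\leq CL},\qquad\sB_L^+,\ \sB_L^-\subseteq\Z[X,Y]_{\leq CL},
\]
whose $\Z$-spans contain all integer polynomials of degree at most $L$, as functions on $S$ and on $S\times\A^1$ respectively, and such that for $\hS(a)\leq1$ and $y\in\olQ$,
\begin{align*}
\hP(\sB_L(a))&\leq C\left(\log^2L+L\hS(a)\right),\\
\hP(\sB_L^\pm(a,y))&\leq C\left(\log^2L+L\hS(a)+L\hat h_{f_a}(y^{\pm1})\right).
\end{align*}
\end{proposition}
\begin{proof}
Let $R_L\subseteq\Q[S]$ be the image of $\Z[X]_{\leq L}$. A product of additive groups means the group generated by the products of their generators. Projective heights of sets of generators add under this operation. For a pair $z=(z_0,z_1)$ in $\Q[S][Y]$, put $\langle z\rangle=\Z z_0+\Z z_1$.

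\smallskip
\noindent\textit{Division.} Inverting the Sylvester matrix of $F$ gives
\begin{equation}\label{eq:syl}
\langle z\rangle^{2d-1}\subseteq R_{2d}\langle z\rangle^{d-1}\langle F(z)\rangle.
\end{equation}
Starting from $\langle z\rangle^e$, apply this as often as possible to $z$, then to $F(z)$, and so on. It is used at most $e/(d-1)\leq2e/d$ times. Hence there is an expansion $e=\sum_je_jd^j$ with $0\leq e_j\leq2d-2$ and
\begin{equation}\label{eq:div}
\langle z\rangle^e\subseteq R_{4e}\prod_j\langle F^{\circ j}(z)\rangle^{e_j}.
\end{equation}

\noindent\textit{One identity from the height inequality.} Put $r=\dim S$, $\beta=4s+1$ and $Z_m=\prod_i\langle z_{i,m}\rangle$. Let $V$ be the closure of the graph of $(y_{i,m})_i$ in $\P^N\times(\P^1)^s$. Let $H$ and $P$ be the restrictions to $V$ of $\sO(1,0,\ldots,0)$ and $\sO(1,\ldots,1)$. If a curve $B\subseteq V_{\olQ}$ meets $S$, then letting $h(a)\to\infty$ along $B$ in \eqref{eq:growth} gives $P\cdot B\geq(d^m/C-C)H\cdot B$. Apply this to a general complete intersection of members of $|P|$. For a large $m$, now fixed, we get
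\[
P^r>2\beta r\,P^{r-1}\cdot H
\]
on each geometric component. By Siu's criterion \cite[Theorem~2.2.15]{Laz04}, $P-2\beta H$ is big. Fix $k$ so large that $k(P-2\beta H)$ has a nonzero section and all sections of $kP$ come from multihomogeneous forms. Restricting to $S$ and clearing denominators, we find a nonzero $u\in\Q[S]$ with
\[
uR_{2\beta k}\subseteq R_kZ_m^k.
\]

\noindent\textit{Iteration.} By \eqref{eq:div}, $Z_m^e\subseteq R_{4se}U_e$, where $U_e=\prod_jZ_{m+j}^{e_j}\subseteq R_{Ce}$. Therefore
\[
u^tR_{2\beta kt}\subseteq R_{kt}Z_m^{kt}\subseteq R_{\beta kt}U_{kt}\qquad(t\geq1).
\]
Let $2^l\leq L<2^{l+1}$, and use this for $t=2^l,\ldots,2,1$. We obtain
\[
u^{2^{l+1}-1}R_L\subseteq W_L:=R_{\beta k}\prod_{i=0}^lU_{k2^i}\subseteq R_{CL}.
\]
If $\hS(a)\leq1$, then $h(a)$ is bounded, and by \eqref{eq:CS} the generators of $Z_j$ have projective height at most $d^j\hS(a)+C$ at $a$. So those of $U_e$ have height at most $C(e\hS(a)+\log2e)$, and those of $W_L$ have height at most $C(L\hS(a)+\log^2L)$.

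Now pass to $\{u\neq0\}$ and add the coordinate $1/u$. The new groups $R'_L$ satisfy $u^LR'_L\subseteq R_{CL}$. Thus $R_L'\subseteq u^{-\nu}W_{CL}\subseteq R'_{C'L}$ for some $\nu=O(L)$. Take for $\sB_L$ the generators of $u^{-\nu}W_{CL}$. The common factor does not change their projective height.

Finally, take $z=(Y,1)$ for $\sB_L^+$ and $z=(1,Y)$ for $\sB_L^-$. By \eqref{eq:div} with $e=L$, the polynomials of degree at most $L$ in $(X,Y)$ lie in $R'_{5L}\prod_j\langle F^{\circ j}(z)\rangle^{e_j}$. Multiply $\sB_{5L}$ by the generators of the last product. The height bound follows from \eqref{eq:CS}.
\end{proof}

\section{Almost intertwined maps}\label{sec:rigid}
Fix a marked family $S$ and a compact set $\sK\subseteq S(\C)$. Let $\mu_a$ be the equilibrium measure of $f_a$. It has no atoms, its support is the Julia set, and $f_a^*\mu_a=d\cdot\mu_a$. Its local potentials are jointly continuous in the parameter and the point. So $\phi^*\mu_a$ depends continuously on $a$ and on the holomorphic map $\phi$. We write $\D_R=\{|z|<R\}$.

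\subsection{Local symmetries}
We use the following two theorems.
\begin{itemize}
\item (Levin \cite[Theorem~1]{Lev90}.) Let $f$ be non-exceptional. If univalent maps $\sigma_k$, defined on a disc centered on the Julia set, preserve the equilibrium measure and tend to the identity, then $\sigma_k$ is the identity for large $k$.
\item (McMullen \cite[Theorem~2.2]{McM87}.) A family of rational maps over an irreducible algebraic curve, in which the attracting cycles have bounded period, is isotrivial or consists of flexible Latt\`es maps.
\end{itemize}
The next lemma is a version of Levin's theorem in families. The normality and rescaling arguments in its proof are adapted from the case of a fixed map; see \cite{Lev90} and \cite[\S~2]{DFG23}.

\begin{lemma}\label{lem:levin}
Let $c_0>0$. Let $\sX$ be the set of pairs $(a,\phi)$, with $a\in\sK$ and $\phi:\D_1\to\P^1$ holomorphic, such that
\[
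\phi^*\mu_a(\D_1)\leq1/2,\qquad\phi^*\mu_a(\overline{\D}_{1/2})\geq c_0.
\]
Then $\sX$ is compact for locally uniform convergence. Moreover, there is $M_0$ such that among any $M_0$ elements of $\sX$ whose measures $\phi^*\mu_a$ are proportional, two have the same parameter $a$.
\end{lemma}
\begin{proof}
The map $\phi$ omits a set of $\mu_a$-measure at least $1/2$. Small discs have small $\mu_a$-measure, uniformly on $\sK$. So $\phi$ omits three points whose mutual distances are bounded below, and the maps $\phi$ form a normal family. Both inequalities are closed conditions, so $\sX$ is compact.

It remains to prove the second assertion in a neighborhood of a given $(a,\phi)\in\sX$. Put $f=f_a$. Let $\sP$ be the set of repelling periodic points of $f$ that lie on no critical orbit. It contains all but finitely many periodic points. For $x\in\sP$, let $\rho_x$ be the multiplier of the continuation of $x$, a holomorphic germ on $S(\C)$ at $a$.

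\smallskip
\noindent\textit{Finitely many multipliers isolate $a$.} By Noetherianity, the ideal generated by all the germs $\rho_x-\rho_x(a)$ is generated by those with $x$ in a finite set $\sP_0$. Suppose that $a$ is not isolated in its fiber under $(\rho_x)_{x\in\sP_0}$. These functions are algebraic, so the fiber contains a branch at $a$ of an irreducible algebraic curve $B$. All $\rho_x$ are constant on this branch. For large $k$, every point of formal period $k$ of $f$ has exact period $k$ and lies in $\sP$. So the multipliers of formal period $k$ are constant and repelling along the branch, hence along $B$. McMullen's theorem then contradicts Definition~\ref{def:fam}(a).

Thus $(\rho_x)_{x\in\sP_0}$ is a finite map near $a$, with fibers of bounded cardinality. It now suffices to prove the following claim. \emph{If $(a_k,\phi_k)$ and $(a_k',\phi_k')$ tend to $(a,\phi)$ and have proportional measures, and $x\in\sP$, then $\rho_k:=\rho_x(a_k)$ equals $\rho_k':=\rho_x(a_k')$ for large $k$.}

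\smallskip
\noindent\textit{Proof of the claim.} Let $b$ be the period of $x$, and put $\rho=\rho_x(a)$. Let $\psi_k,\psi_k',\psi:\C\to\P^1$ be the Poincar\'e linearizing maps at the continuations of $x$, normalized so that $\psi_k,\psi_k'\to\psi$. Let $\omega_k,\omega_k',\omega$ be the pullbacks of the respective equilibrium measures. Then $\omega_k(\rho_kE)=d^b\omega_k(E)$ for Borel sets $E$, and likewise for $\omega_k'$ and $\omega$. By Levin's theorem, the group $G$ of affine maps preserving $\omega$ is discrete.

The open set $\phi(\D_1)$ meets the Julia set, and $x$ lies on no critical orbit. So there are $l\geq0$ and $w\in\D_1$ such that $f^{\circ l}\circ\phi$ maps $w$ to $x$ without ramification. Using local inverses, define
\[
\vartheta_k=(\psi_k')^{-1}\circ(f_{a_k'}^{\circ l}\circ\phi_k')\circ(f_{a_k}^{\circ l}\circ\phi_k)^{-1}\circ\psi_k
\]
on a fixed disc about $0$. These maps tend to the identity, and $\vartheta_k^*\omega_k'$ is proportional to $\omega_k$. The same proportionality holds for
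\begin{equation}\label{eq:zoom}
z\longmapsto(\rho_k')^{m'}\vartheta_k(\rho_k^{-m}z)\qquad(m,m'\geq0).
\end{equation}

Suppose that $\vartheta_k(0)\neq0$ along a subsequence. Choose $m,m'\to\infty$ so that $(\rho_k')^{m'}\vartheta_k(0)$ and $(\rho_k')^{m'}\rho_k^{-m}$ stay in a compact subset of $\C^\times$. A limit of \eqref{eq:zoom} is an affine automorphism $g$ with $g(0)\neq0$ and $g^*\omega$ proportional to $\omega$. The commutator of $g$ and $z\mapsto\rho z$ is a nontrivial translation in $G$. Its conjugates under $z\mapsto\rho^{-j}z$ lie in $G$ and tend to the identity, a contradiction.

So $\vartheta_k(0)=0$ for large $k$. Fix such a $k$, and let $m,m'\to\infty$ with $(\rho_k')^{m'}\rho_k^{-m}$ in a compact subset of $\C^\times$. A limit of \eqref{eq:zoom} is now a linear map pulling $\omega_k'$ back to a multiple of $\omega_k$. Hence $\omega_k(\rho_k'E)=d^b\omega_k(E)$, and $\omega_k$ is invariant under multiplication by $\zeta_k=\rho_k'/\rho_k$. Since $\omega_k$ is nonzero, locally finite and without atoms, $|\zeta_k|=1$. Also $\zeta_k\to1$. If $\zeta_k\neq1$ infinitely often, then $G$ contains all rotations, again a contradiction.
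\end{proof}

\subsection{Correspondences of small energy}
Normalize $dd^c\log|z|=\delta_0$. For a smooth real function $\chi$ on a compact Riemann surface, put $\sE(\chi)=\int d\chi\wedge d^c\chi$. For a signed measure $\nu$ of mass zero, put
\[
\|\nu\|=\sup\left\{\int\chi\,d\nu\colon\sE(\chi)\leq1\right\}.
\]

\begin{proposition}\label{prop:rigid}
There is $M_0=M_0(S,\sK)$ such that for every $\rho>0$ there is $\epsilon>0$ with the following property. Let $\Delta\geq1$, and let $W$ be a compact Riemann surface of genus at most $\Delta$. For $1\leq i\leq M_0$, let $a_i\in\sK$, let $\pi_i:W\to\P^1$ have degree in $[\Delta,d\Delta]$, and put $\nu_i=\pi_i^*\mu_{a_i}/\deg\pi_i$. If $\Delta\|\nu_i-\nu_1\|\leq\epsilon$ for all $i$, then two of the $a_i$ are at distance less than $\rho$.
\end{proposition}
\begin{proof}
There is $c_0>0$ such that for each $a\in\sK$ one can find nine M\"obius embeddings $\iota:\D_2\to\P^1$ with disjoint images and
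\[
\iota^*\mu_a(\D_2)\leq1/(4d),\qquad\iota^*\mu_a(\D_{1/4})\geq2dc_0.
\]
Indeed, small discs centered on the Julia set of one parameter work for all nearby parameters. Take $M_0$ from Lemma~\ref{lem:levin}. Suppose that the assertion fails for some $\rho$, and take a sequence of counterexamples with $\epsilon\to0$.

By Riemann--Hurwitz, the total ramification of $\pi_1$ is less than $4\deg\pi_1$. Over one of the nine discs for $a_1$, it is therefore less than $(\deg\pi_1)/2$. A component of degree $k\geq2$ over this disc carries ramification at least $k-1\geq k/2$. So some component has degree one, and the corresponding $\iota$ lifts to an embedding $\beta:\D_2\to W$.

Put $\phi_i=\pi_i\circ\beta$. For $\chi\in C_c^\infty(\D_2)$, conformal invariance of $\sE$ gives
\[
\left|\int\chi\,\phi_i^*\mu_{a_i}-\frac{\deg\pi_i}{\deg\pi_1}\int\chi\,\iota^*\mu_{a_1}\right|\leq d\,\epsilon\,\sE(\chi)^{1/2}\longrightarrow0.
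\]
The ratio of degrees lies in $[1/d,d]$. Hence $(a_i,\phi_i|_{\D_1})\in\sX$ eventually. Passing to the limit along a subsequence gives $M_0$ elements of $\sX$ with proportional measures and distinct parameters. This contradicts Lemma~\ref{lem:levin}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
We prove both parts of Theorem~\ref{thm:fam} together. By Noetherian induction, we may assume that $S$ satisfies the conclusion of Proposition~\ref{prop:bases}. Using the Chebotarev density theorem, choose $D_0(K)\geq\max\{2,[K:\Q]\}$ so that, for all $X\geq D_0(K)$, at least $X$ primes below $X^2$ split completely in $K$.

Suppose that part (1) or part (2) fails. Then for each $j\geq1$ there are $D_j\geq2$ and a finite set $\Sigma_j\subseteq S(\olQ)$ with
\[
\#\Sigma_j>D_j^j,\qquad\hS(a)\leq D_j^{-j},\qquad[\sL_a(a):\sL_a]\leq D_j\quad(a\in\Sigma_j).
\]
In case (1), each $\sL_a$ is $n$-admissible. In case (2), $\sL_a=K_j^{\mathrm{ab}}$ and $D_j\geq D_0(K_j)$.

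\subsection{Relations of moderate degree}
Fix a nonprincipal ultrafilter on the indices $j$, and drop $j$ from the notation. All objects below may depend on $j$, except for \emph{constants}. All assertions are meant for a set of indices in the ultrafilter. A nonnegative quantity is
\begin{itemize}
\item \emph{moderate} if it is at most $D^k$ for some constant $k$, and \emph{huge} otherwise;
\item \emph{non-negligible} if it is at least $D^{-k}$ for some constant $k$, and \emph{negligible} otherwise.
\end{itemize}
For quantities that depend on a point or a place, the bounds must be uniform. Since $D\geq2$, constants are moderate, and a negligible quantity is smaller than any positive constant. Our hypothesis says that $\#\Sigma$ is huge and that $\hS$ is negligible on $\Sigma$.

A \emph{tuple} on a subset $\Sigma'\subseteq\Sigma$ is a map $x:\Sigma'\to\olQ^k$ with $k$ constant. We write $a$ also for the tautological tuple. A \emph{relation} for $x$ is a nonzero integer polynomial of moderate degree that vanishes at all values of $x$. A tuple with no relation is \emph{independent}. Let $\dim x$ be the largest length of an independent subtuple. Let $H_x(L)$ be the dimension of the $\Q$-space of functions $P(x)$ on $\Sigma'$, where $P$ has rational coefficients and degree at most $L$.

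We use B\'ezout's theorem in the following form. If $V\subseteq\A^k$ is defined over $\Q$ by equations of degree at most $L$, then the degrees of its geometric components add up to at most $L^k$. By projection we get:
\begin{enumerate}
\item[(B)] On the set of points where $V$ has local dimension at most $r$, any $r+1$ coordinates satisfy a nonzero equation over $\Q$ of degree at most $L^k$.
\end{enumerate}

\begin{lemma}\label{lem:dim}
Let $x$ be a tuple on a nonempty set, and put $r=\dim x$.

\textup{(1)} There is a moderate $\Delta$ with $L^r/r!\leq H_x(L)\leq\Delta L^r$ for all moderate integers $L\geq1$.

\textup{(2)} Replacing each value of $x$ by a Galois conjugate does not change $\dim x$.

\textup{(3)} Let $y$ be a tuple of length one. If $(x,y)$ has a relation $G$ such that $G(x,\cdot)\neq0$ at every point, then $\dim(x,y)=r$.

\textup{(4)} If $h(x)$ is moderate and $x$ has a relation, then it has one of moderate height.
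\end{lemma}
\begin{proof}
Choose a relation for each subtuple of length $r+1$, all of degree at most a moderate $\Delta_0$.

(1) The lower bound is clear. Fix a monomial order refining the degree. A monomial with $r+1$ exponents at least $\Delta_0$ is divisible by the leading monomial of a chosen relation. So the other monomials span, and this gives the upper bound.

(2) Relations have rational coefficients.

(3) The chosen relations define a set of dimension at most $r$. Together with $G$, they define a set of local dimension at most $r$ at each value of $(x,y)$. Apply (B).

(4) Among the monomials of a relation, take a minimal $\Q$-linearly dependent set, of moderate size $k$. The matrix of their values at all Galois conjugates of all values of $x$ has rank $k-1$, and its kernel is defined over $\Q$. By Cramer's rule this kernel has moderate projective height.
\end{proof}

Call $\Sigma'\subseteq\Sigma$ \emph{large} if $\#\Sigma'\geq c\,\#\Sigma$ for a constant $c>0$. To \emph{shrink} $\Sigma$ is to replace it by a large subset. This preserves our hypotheses and all relations. A given tuple has a constant number of subtuples. So after shrinking we may assume that it is \emph{stable}: its independent subtuples stay independent on every large subset.

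Make $a$ stable and put $r=\dim a$. We have $r\geq1$, since otherwise each coordinate would take only moderately many values. Fix an independent subtuple $t$ of length $r$. Each remaining coordinate $x$ of $a$ satisfies a relation $G_x(t,x)=0$ of moderate height and positive degree in $x$. Let $\ell\in\Z[X_1,\ldots,X_r]$ be the product of the leading coefficients of the $G_x$ with respect to $x$. It is nonzero and has moderate degree and height.

\subsection{A prime of almost good reduction}
\begin{proposition}\label{prop:prime}
Let $p$ be a moderate prime with $\ell\not\equiv0\pmod p$. After shrinking $\Sigma$, there are a negligible $\lambda$ and a non-negligible $\theta$ such that
\[
\mm_p\{v\colon\lambda_v(a)\leq\lambda\}\geq\theta\qquad(a\in\Sigma).
\]
\end{proposition}
\begin{proof}
Let $\Sigma'$ be large and let $L$ be a moderate positive integer. Let $\Lambda$ be the group of functions on $\Sigma'$ generated by $\sB=\sB_{2L}$. Let $\Lambda_0\subseteq\Lambda$ consist of the integer polynomials in $t$ of degree at most $L$. Denote their ranks by $H$ and $H_0$. By Lemma~\ref{lem:dim}(1) and stability, $H_0/H\geq2\theta$ for a non-negligible $\theta$ independent of $L$ and $\Sigma'$.

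We claim that $\Lambda_0\cap p\Lambda=p\Lambda_0$. Otherwise $P(t)=pQ(a)$ on $\Sigma'$, where $P,Q$ are integer polynomials of degree at most a moderate integer $k$, and $P\not\equiv0\pmod p$. For each remaining coordinate $x$, the function $\ell(t)x$ is a root of an integer polynomial $\widetilde G_x(t,Z_x)$ of moderate degree, monic in $Z_x$. Write $\ell(t)^kQ(a)=\widetilde Q(t,(\ell(t)x)_x)$. Consider the norm of $\ell^kP-p\widetilde Q$ from
\[
\Z[X_1,\ldots,X_r][(Z_x)_x]/(\widetilde G_x)_x
\]
to $\Z[X_1,\ldots,X_r]$, over which this algebra is free of moderate rank. The norm has moderate degree and vanishes at $t$ on $\Sigma'$. It is nonzero, being congruent modulo $p$ to a power of $\ell^kP$. This contradicts stability and proves the claim.

For $a\in\Sigma$, let $\lambda(a)$ be the least number with $\mm_p\{v\colon\lambda_v(a)\leq\lambda(a)\}\geq\theta$. Let $\lambda$ be a median of these numbers. It suffices to show that $\lambda$ is negligible. Suppose not, and take $\Sigma'=\{a\colon\lambda(a)\geq\lambda\}$. Let $T\geq2$ be a moderate integer with $T\lambda\geq\log p$, and take $L=T^2$.

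By the claim, $\Lambda$ has index $p^{TH_0}$ in $\Lambda'=\Lambda+p^{-T}\Lambda_0$. Choose a basis $\beta_1,\ldots,\beta_H\in\sB$ of $\Lambda\otimes\Q$. Minkowski's theorem gives a nonzero $\xi=\sum n_i\beta_i\in\Lambda'$ with $n_i\in\Q$ and $|n_i|\leq p^{-2\theta T}$. Pick $a\in\Sigma'$ with $\xi(a)\neq0$. Then
\[
\frac{|\xi(a)|_v}{\|\sB(a)\|_v}\leq
\begin{cases}
Hp^{-2\theta T}&\text{if }v\mid\infty,\\
p^T&\text{if }v\mid p\text{ and }\lambda_v(a)<\lambda,\\
1&\text{otherwise.}
\end{cases}
\]
For the last line at $v\mid p$, note that the values of $p^{-T}\Lambda_0$ are bounded by
\[
p^T\ee^{L\lambda_v(a)}\leq\ee^{2L\lambda_v(a)}\leq\|\sB(a)\|_v,
\]
because the $\Z$-span of $\sB$ contains all monomials of degree at most $2L$. The places in the second line have measure at most $\theta$. The product formula yields
\[
\theta T\log p\leq\log H+\hP(\sB(a))\leq C\log^2T.
\]
This is false when $T$ exceeds a sufficiently large constant power of $D$.
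\end{proof}

\subsection{Closed tubes}
Call a tuple $x$ \emph{small} if there is a constant $C$ such that, for every moderate integer $L\geq2$, some finite set $\sB$ of integer polynomials of degree at most $CL$ has these two properties: the $\Z$-span of $\sB(x)$ contains all monomials in $x$ of degree at most $L$, and $\hP(\sB(x))\leq C\log^2L$.

By Proposition~\ref{prop:bases}, $a$ is small. So is $(a,y)$ if $\hat h_{f_a}(y)$ or $\hat h_{f_a}(1/y)$ is negligible. Smallness is preserved by pointwise Galois conjugation. It is also preserved by concatenation, by taking products of the sets $\sB$.

\begin{proposition}\label{prop:tube}
Let $p$ be a moderate prime. Let $x$ and $b$ be tuples of the same length $k$ on a nonempty subset of $\Sigma$, with $x$ small. Let $\theta,\gamma$ be non-negligible and $\lambda$ negligible. Suppose that at each point the inequalities
\[
\lambda_v(b)\leq\lambda,\qquad\|x-b\|_v\leq\ee^{-\gamma}
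\]
hold on a set of places $v\mid p$ of measure at least $\theta$. Then $\dim x\leq\dim b$.
\end{proposition}
\begin{proof}
We may assume $\gamma\leq\log2$. Suppose that $\dim x>\dim b$. Let $T\geq2$ be a moderate integer, and put $L=T^{k+2}$ and $H=H_x(L)$. Choose $P_1,\ldots,P_H\in\sB$ such that the functions $P_i(x)$ are linearly independent over $\Q$. For $\mathbf n\in\Z^H$, put $P_{\mathbf n}=\sum n_iP_i$ and
\[
J(\mathbf n)=\left(\partial_IP_{\mathbf n}(b)\right)_{|I|<T},
\]
where $\partial_I$ denotes the divided derivative. By Lemma~\ref{lem:dim}(1), the free abelian group $\Lambda=J(\Z^H)$ has rank at most
\[
T^kH_b(CL)\leq\Delta T^kH/L=\Delta H/T^2,
\]
with $\Delta$ moderate and independent of $T$. If $T>\Delta\log_2p$, then $\#(\Lambda/p^T\Lambda)<2^H$. By the pigeonhole principle, there is a nonzero $\mathbf n\in\{0,\pm1\}^H$ with $J(\mathbf n)\in p^T\Lambda$.

Pick a point at which $\xi=P_{\mathbf n}(x)\neq0$. At the given places, every integer polynomial of degree at most $CL$ has absolute value at most $\ee^{CL\lambda}\leq\ee$ at $b$. In the Taylor expansion
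\[
\xi=\sum_I\partial_IP_{\mathbf n}(b)(x-b)^I,
\]
the terms with $|I|<T$ gain a factor $p^{-T}$, and the others gain a factor $\ee^{-\gamma T}$. Since $\|\sB(x)\|_v\geq1$, we get $|\xi|_v\leq\ee^{1-\gamma T}\|\sB(x)\|_v$ there. At the other finite places $|\xi|_v\leq\|\sB(x)\|_v$, and at infinite places $|\xi|_v\leq H\|\sB(x)\|_v$. The product formula gives
\[
\theta(\gamma T-1)\leq\log H+C\log^2L\leq C\log^2T.
\]
This is false when $T$ exceeds a sufficiently large constant power of $D$.
\end{proof}

\subsection{Inertia and Frobenius}
The following local statement is a variant of \cite[Lemma~3.5]{Zha26} and of the congruences in \cite{AZ00}.

\begin{lemma}\label{lem:local}
Let $k/\Q_p$ be finite, with uniformizer $\varpi$ and residue field of order $q$. Let $E/k$ be a finite abelian extension. Either its ramification index is at most $q-1$, or $\Gal(E/k)$ has a subgroup of order $p$ whose elements $\tau$ satisfy
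\[
|\tau(x)-x|\leq|\varpi|^{1/q}|x|\qquad(x\in E).
\]
\end{lemma}
\begin{proof}
By \cite{LT65}, $E\subseteq k'(\xi_m)$, where $k'/k$ is finite unramified and $\xi_m$ is a primitive $\varpi^m$-torsion point of a Lubin--Tate group. Take $m\geq1$ minimal. If $m=1$, the first alternative holds. Otherwise $\Gal(k'(\xi_m)/k'(\xi_{m-1}))$ has order $q$ and acts nontrivially on $E$. Each of its elements $\tau$ translates $\xi_m$ by a $\varpi$-torsion point. So
\[
|\tau(\xi_m)/\xi_m-1|\leq|\varpi|^{\frac1{q-1}-\frac1{q^{m-1}(q-1)}}\leq|\varpi|^{1/q}.
\]
The inequality follows, since the power basis generated by $\xi_m$ is orthogonal over $k'$.
\end{proof}

Fix a constant $C_0\geq1$ with $h(a)\leq C_0$ on $\Sigma$. Put
\[
\sK=\{a\in S(\C)\colon\|a\|\leq\ee^{8C_0}\},\qquad M=2M_0(S,\sK).
\]
Only moderately many primes divide all coefficients of $\ell$. So there is a moderate prime $p>M$ with $\ell\not\equiv0\pmod p$, such that $p>n$ in case (1) and $p$ splits completely in $K$ in case (2). Apply Proposition~\ref{prop:prime} to this prime, and keep its $\lambda$.

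\begin{proposition}\label{prop:conj}
After shrinking $\Sigma$, there are moderate powers $q_1,\ldots,q_M\geq1$ of $p$ and a non-negligible $\gamma\leq\log2$ with the following property. Each $a\in\Sigma$ has distinct Galois conjugates $a_1=a,a_2,\ldots,a_M$ such that
\[
\lambda_v(a)\leq\lambda,\qquad\|a_i-a^{q_i}\|_v\leq\ee^{-\gamma}\quad(1\leq i\leq M)
\]
on a set $\Omega_a$ of places above $p$ of non-negligible measure.
\end{proposition}
\begin{proof}
Fix $a$, let $K$ be the base field of $\sL_a$, and let $K'$ be the fixed field of the center of $\Gal(\sL_a/K)$. The completions of $K'$ above $p$ have bounded degree over $\Q_p$. In case (2) this is clear. In case (1), the local Galois groups of $K'/K$ have exponent at most $n<p$. They are therefore tame, hence metacyclic of order at most $n^2$.

Put $E=K'(a)$ and $E_0=E\cap\sL_a$. Then $[E:E_0]\leq D$, the extension $E_0/K$ is Galois, and $\Gal(E_0/K')$ is central in $\Gal(E_0/K)$. Since $[K:\Q]$ is moderate, there is a set $\Omega$ of places, of non-negligible measure, which satisfy $\lambda_v(a)\leq\lambda$ and lie over one place of $K$. Fix $v_0\in\Omega$. Write each $v\in\Omega$ as $g_vv_0$, with $g_v\in\Gal(\olQ/K)$ depending continuously on $v$.

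Apply Lemma~\ref{lem:local} to the completion of $E_0/K'$ at $v_0$. The number $q$ is moderate and takes boundedly many values as $a$ varies. After shrinking $\Sigma$, we may assume that $q$ and the alternative in the lemma are the same for all $a$.

\smallskip
\textbf{Case 1.} Suppose that the ramification index is at most $q-1$.

At every $v\in\Omega$, the ramification index of $E/\Q$ is then at most a moderate number $e$. Since $\lambda$ is negligible, $\lambda_v(a)=0$. So $\|a-b_v\|_v\leq p^{-1/e}$ for a tuple $b_v$ whose entries are zero or roots of unity of order prime to $p$.

Let $\sigma\in\Gal(\olQ/K')$ be a Frobenius element at $v_0$. Then $\sigma_v=g_v\sigma g_v^{-1}$ is a Frobenius element at $v$. We have $\sigma_v(b_v)=b_v^q$, and hence
\[
\|\sigma_v^i(a)-a^{q^i}\|_v\leq p^{-1/e}.
\]
By centrality, $\sigma_v|_{E_0}$ does not depend on $v$. So for each $i$, the point $\sigma_v^i(a)$ takes at most $D$ values. On a subset $\Omega_a\subseteq\Omega$ of relative measure at least $D^{-M}$, the points $a_i=\sigma_v^{i-1}(a)$, $1\leq i\leq M$, do not depend on $v$. Put $q_i=q^{i-1}$.

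If two of the $a_i$ coincide, then $\sigma_v^{M!}(a)=a$ on $\Omega_a$. So the entries of $b_v$ are roots of $X^{q^{M!}}-X$. There are moderately many such tuples, and one of them, $b$, occurs on a set of non-negligible measure. If this happened on a large subset of $\Sigma$, Proposition~\ref{prop:tube} would give $r\leq\dim b=0$. Hence the $a_i$ are distinct after shrinking $\Sigma$.

\smallskip
\textbf{Case 2.} Suppose that the second alternative holds.

Choose distinct elements $\tau_1=1,\tau_2,\ldots,\tau_M$ of the subgroup of order $p$, and let $\tau$ be one of them. By centrality, $|\tau(x)-x|_v\leq\delta|x|_v$ for all $x\in E_0$ and all $v\in\Omega$. Here $\delta=|\varpi|^{1/q}$, and $\log(1/\delta)$ is non-negligible. Put
\[
\Phi(U_0,U)=\operatorname{N}_{E/E_0}(U_0+a\cdot U).
\]
Then $\tau\Phi=\prod_{a'}(U_0+a'\cdot U)$, where $a'$ runs over the images of $a$ under the extensions of $\tau$ to $E$. For the Gauss norm, $\|\tau\Phi-\Phi\|_v\leq\delta\|\Phi\|_v=\delta\|\tau\Phi\|_v$. Substituting $U_0=-a\cdot U$ kills $\Phi$ and gives
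\[
\prod_{a'}\|a'-a\|_v\leq\delta\prod_{a'}\ee^{\lambda+\lambda_v(a')}.
\]
So some $a'$ satisfies $\|a'-a\|_v\leq\delta^{1/D}\ee^{\lambda+\lambda_v(a')}$. As $\delta^{1/D}\ee^\lambda<1$, the ultrametric inequality forces $\lambda_v(a')\leq\lambda_v(a)$. Therefore $\|a'-a\|_v\leq\delta^{1/(2D)}$.

On a subset $\Omega_a\subseteq\Omega$ of relative measure at least $D^{-M}$, we can make the choice $a'=a_i$ for $\tau=\tau_i$ independently of $v$, with $a_1=a$. The $a_i$ are distinct, because $E=K'(a)$ and the $\tau_i$ are distinct. Put $q_i=1$.
\end{proof}

\subsection{Curves of small points}
\begin{proposition}\label{prop:curve}
There are a point $a\in\Sigma$, a negligible $\eta$, and irreducible curves $\Gamma_1,\ldots,\Gamma_M\subseteq\P^1\times\P^1$ over $\olQ$, of moderate degree and dominating both factors, with the following property. For all but finitely many $(z,z')\in\Gamma_i$ with $z$ preperiodic under $f_a$, one has $\hat h_{f_{a_i}}(z')\leq\eta$.
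\end{proposition}
\begin{proof}
Choose $m$ such that $d^m$ is huge, while $d^{2m}\hS$, $d^{2m}\lambda$ and $d^{mN}/\#\Sigma$ are negligible. For instance, take $d^m$ within a factor $d$ of the $4N$-th root of $\min\{1/\max_\Sigma\hS,1/\lambda,\#\Sigma\}$.

\smallskip
\textbf{Step 1. An independent point of a marked orbit.}

Shrink $\Sigma$ so that each $y_{i,m}$ is everywhere finite or everywhere infinite, and so that $a$ and the finite $y_{i,m}$ together form a stable tuple. We claim that $(t,y_{i,m})$ is independent for some finite $y_{i,m}$.

Otherwise, for each $i$ there is a nonzero integer polynomial $P_i$, homogeneous in its last two variables and of degree at most a moderate $L$, with $P_i(t;z_{i,m})=0$ on $\Sigma$. By stability, all the forms $P_i(t;\cdot)$ are nonzero on a large subset $\Sigma'$. Let $V\subseteq S$ be defined by the equations $P_i(t;z_{i,m})=0$.

Suppose that an irreducible curve $B\subseteq V_{\olQ}$ meets $\Sigma'$. The forms are nonzero at all but finitely many $b\in B(\olQ)$, and there $h(y_{i,m}(b))\leq Lh(b)+O(1)$, with an error independent of $b$. Letting $h(b)\to\infty$ in \eqref{eq:growth} gives $d^m/C-C\leq sL$, which is false. So the points of $\Sigma'$ are isolated in $V$. B\'ezout's theorem gives $\#\Sigma'\leq(CLd^m)^N$, contrary to the choice of $m$.

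Fix $y=y_{i_0,m}$ with $(t,y)$ independent. We do not shrink $\Sigma$ again. The least degree $L^*$ of a nonzero integer polynomial vanishing at $(t,y)$ on $\Sigma$ is huge. Choose $l\leq m$ with $d^l$ huge and $d^{l(2N+2)}/L^*$ negligible. Call a subset of $\Sigma$ \emph{thin} if some nonzero integer polynomial in $(t,y)$, of degree at most a moderate multiple of $d^{l(2N+2)}$, vanishes on it. Then $\Sigma$ is not the union of a constant number of thin sets. So it suffices to construct $\Gamma_i$ for one index $i$ and all $a$ outside a thin set.

Write $a'=a_i$, $Q=q_i$ and $w=y_{i_0,m+l}$. Let $y',w'$ be the values of $y,w$ at $a'$.

\smallskip
\textbf{Step 2. Relations.}

Proposition~\ref{prop:tube} and Lemma~\ref{lem:dim}(3) give $\dim(a,a')\leq\dim(a,a^Q)=r$. Thus every coordinate $x$ of $(a,a')$ outside $t$ satisfies a relation $G_x(t,x)=0$.

Let $u$ be $y$ or $w$, and let $z$ be the corresponding pair $z_{i_0,m}$ or $z_{i_0,m+l}$. Let $v\in\Omega_a$. By \eqref{eq:syl},
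\[
\ee^{-2d\lambda}\|Z\|_v^d\leq\|F_a(Z)\|_v\leq\ee^\lambda\|Z\|_v^d
\]
for every pair $Z$. So $\bigl|\log\|z(a)\|_v\bigr|$ is negligible. The entries of $z$ are integer polynomials of degree at most $2d^{2m}$, and $z(X^Q)\equiv z(X)^Q\pmod p$. Hence
\[
\|z(a')-z(a)^Q\|_v\leq\exp(-\gamma+2d^{2m}Q\lambda).
\]
Dividing by the larger coordinate, we get
\[
|(u')^{\pm1}-u^{\pm Q}|_v\leq\ee^{-\gamma/2}\quad\text{whenever }|u^{\pm1}|_v\leq1.
\]
Split $\Sigma$ into parts $\Sigma^\pm$ on which $|u^{\pm1}|_v\leq1$ holds on at least half of $\Omega_a$. The height $\hat h_{f_a}(u)$ is negligible. So on each nonempty part, Proposition~\ref{prop:tube} gives
\[
\dim\left(a,u^{\pm1},a',(u')^{\pm1}\right)\leq\dim\left(a,u^{\pm1},a^Q,u^{\pm Q}\right)\leq r+1.
\]
Thus $(t,u^{\pm1},(u')^{\pm1})$ has a relation there, which by Lemma~\ref{lem:dim}(4) we may take of moderate height. Homogenize these relations and multiply them. We obtain a nonzero integer polynomial $P_u(t;Z,Z')$ of moderate degree and height, bihomogeneous in the pairs $Z,Z'$, with $P_u(t;u,u')=0$ on $\Sigma$.

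\smallskip
\textbf{Step 3. A common component.}

Discard the thin set on which one of $G_x(t,\cdot)$, $P_y(t;\cdot,\cdot)$, $P_w(t;\cdot,\cdot)$ is the zero polynomial. At each remaining point, the last two define curves $V_y,V_w\subseteq\P^1\times\P^1$. With $\Psi=(f_a^{\circ l},f_{a'}^{\circ l})$, we have $(y,y')\in V_y\cap\Psi^{-1}(V_w)$. Each of the following conditions holds only on a thin set.

(i) \emph{The point $(y,y')$ is isolated in this intersection.} Consider the subset of $\A^{2N+2}$, with coordinates $(a,a',y,y')$, defined by the $G_x$, by $P_y$, and by $P_w(t;F_a^{\circ l}(y,1),F_{a'}^{\circ l}(y',1))$. These equations have degree at most a moderate multiple of $d^l$. Our point is isolated in its fiber over $t$, so the local dimension there is at most $r$. Apply (B) to the coordinates $(t,y)$.

(ii) \emph{The curve $V_y$ contains $\{y\}\times\P^1$.} Then a nonzero coefficient of $P_y$, viewed as a form in $Z'$, vanishes at $(t,y)$.

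(iii) \emph{The curve $V_y$ contains $\P^1\times\{y'\}$.} On this set, $(t,y')$ has a relation for the same reason. Lemma~\ref{lem:dim}(2),(3) then give
\[
\dim(a,y)=\dim(a',y')\leq\dim(t,a',y')=\dim(t,y')\leq r
\]
on it. So $(t,y)$ has a relation on this set.

Outside these sets, let $\Gamma_i$ be an irreducible curve through $(y,y')$ in $V_y\cap\Psi^{-1}(V_w)$. It has moderate degree and dominates both factors. Let $(z,z')\in\Gamma_i$ with $z$ preperiodic. By \eqref{eq:CS}, $f_a^{\circ l}(z)$ has bounded height. With finitely many exceptions, $P_w(t;f_a^{\circ l}(z),\cdot)$ is nonzero, so its root $f_{a'}^{\circ l}(z')$ has moderate height. Therefore $\hat h_{f_{a'}}(z')$ is at most a moderate multiple of $d^{-l}$, which is negligible.
\end{proof}

\subsection{The archimedean contradiction}
\begin{proof}[End of the proof of Theorem~\ref{thm:fam}]
Take $a$ and the $\Gamma_i$ from Proposition~\ref{prop:curve}. Let $W$ be the normalization of an irreducible curve in
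\[
\left\{(z_1,\ldots,z_M)\in(\P^1)^M\colon(z_1,z_i)\in\Gamma_i\text{ for }2\leq i\leq M\right\}.
\]
The projections $\pi_i:W\to\P^1$ are nonconstant. Since $M$ is constant, their degrees and the genus of $W$ are at most a moderate $\Delta$. Compose each $\pi_i$ with an iterate of $f_{a_i}$ so that $\Delta\leq\deg\pi_i\leq d\Delta$. This multiplies canonical heights by moderate factors. So, for a new negligible $\eta>0$, infinitely many $w\in W(\olQ)$ satisfy $\hat h_{f_{a_i}}(\pi_i(w))\leq\eta$ for all $i$.

Work over a totally imaginary number field of definition, with intersection numbers normalized over $\Q$. Let $\overline L_i$ be the pullback under $\pi_i$ of $\sO(1)$ with the canonical adelic metric of $f_{a_i}$, divided by $\deg\pi_i$. It is semipositive of degree one, and $\overline L_i^2=0$. The essential minimum of $\overline L_i+\overline L_k$ is at most $2\eta$. By \cite[Theorem~1.10]{Zha95}, it is at least $(\overline L_i+\overline L_k)^2/4$. Hence
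\[
-(\overline L_i-\overline L_k)^2=(\overline L_i+\overline L_k)^2\leq8\eta.
\]
By the arithmetic Hodge index theorem \cite{YZ17}, an integrable adelic line bundle of degree zero on a curve has nonpositive square. Let $\nu_{i,v}$ be the curvature of $\overline L_i$ at $v\mid\infty$. Multiplying the archimedean metrics of $\overline L_i-\overline L_k$ by smooth functions $\ee^{-\chi_v}$ changes its square by
\[
\int\left(2\int\chi_v\,d(\nu_{i,v}-\nu_{k,v})-\sE(\chi_v)\right)d\mm_\infty.
\]
Taking the supremum over the $\chi_v$, we obtain
\[
\int\|\nu_{i,v}-\nu_{k,v}\|^2\,d\mm_\infty\leq8\eta.
\]
We also have $\int\lambda_v(a_i)\,d\mm_\infty\leq C_0$. For $i\neq k$, the product formula applied to a nonzero coordinate of $a_i-a_k$ gives
\[
\int\log^+\|a_i-a_k\|_v^{-1}\,d\mm_\infty\leq2C_0+\log2.
\]
By Markov's inequality, each of the following fails only on a set of $v\mid\infty$ of measure at most $1/4$:
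\begin{itemize}
\item at least $M/2=M_0$ of the $a_i$ lie in $\sK$ under the embedding given by $v$;
\item $\|a_i-a_k\|_v\geq\rho:=\exp(-4M^2(2C_0+\log2))$ for all $i\neq k$;
\item $\|\nu_{i,v}-\nu_{k,v}\|^2\leq32M^2\eta$ for all $i,k$.
\end{itemize}
Choose $v$ satisfying all three. The number $\rho$ is constant, and $\Delta\|\nu_{i,v}-\nu_{k,v}\|$ is negligible. Applied to $M_0$ of the parameters in $\sK$, Proposition~\ref{prop:rigid} gives a contradiction. This proves Theorem~\ref{thm:fam}, and with it Theorem~\ref{thm:main}.
\end{proof}

\section{Specializations of a marked point}\label{sec:app}
\begin{proof}[Proof of Theorem~\ref{thm:pair}]
After a change of coordinate, $c$ is not identically $\infty$. Only finitely many $f_t$ are exceptional. After removing finitely many closed points, we may therefore assume that $B$ is smooth and affine, $c$ is regular, no $f_t$ is exceptional, and $f$ has a lift $F$ with invertible resultant.

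Since $f$ is non-isotrivial and $c$ is not preperiodic, the canonical height $\hat h_f(c)$ over $\olQ(B)$ is positive \cite[Corollary~1.8]{Bak09}. Let $h_B$ be a height of degree one on the smooth completion of $B$. By \cite[Theorem~4.1]{CS93},
\[
\hat h_{f_t}(c(t))/h_B(t)\longrightarrow\hat h_f(c)\qquad\text{as }h_B(t)\to\infty.
\]
This gives condition (b) of Definition~\ref{def:fam} on $B$ and on its Galois conjugates. So $B$, viewed as a scheme over $\Q$, is a marked family. The field of definition of $t$ as a point of this scheme is $K_0(t)$. Now apply Theorem~\ref{thm:fam}, and enlarge $\kappa$ to account for the removed points.
\end{proof}

\end{document}
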